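\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\cC}{\mathcal C}

\begin{document}

\baselineskip=17pt

\title[Non-linear norm form inequalities]{On the number of solutions of non-linear norm form inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In 2001 Thunder proved Schmidt's conjecture: if a decomposable form inequality $|F(\mathbf x)|\le m$ of degree $d$ in $n$ variables has finitely many solutions for each $m$, then it has $O_{n,d}(m^{n/d})$ of them. We establish this bound, and an asymptotic formula of Mahler's type, for norms of forms of any degree whose conjugates have no common zero, and for more general products of norms. Certain explicitly described solutions are set aside. For the norm of a general form over a field of degree at least $2n$ there are no such solutions, and the error term is also independent of the coefficients.
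\end{abstract}

\subjclass[2020]{Primary 11D75, 11D45; Secondary 11D57, 11J87}

\keywords{norm forms, Subspace Theorem, determinant method}

\maketitle

\section{Introduction}

Let $F$ be a form of degree $d$ in $X_1,\dots,X_n$ with integer coefficients, where $d>n\ge2$. For a positive integer $m$ write $N^*_F(m)$ for the number of $\ba$ in $\Z^n$ which satisfy
\begin{equation}\label{ineq}
0<|F(\ba)|\le m,
\end{equation}
and write $V_F$ for the volume of $\{\bx\in\R^n:|F(\bx)|\le1\}$. The real solutions of \eqref{ineq} fill a set of volume $V_Fm^{n/d}$. Does this volume predict $N^*_F(m)$? Is there an upper bound of order $m^{n/d}$ in which the coefficients of $F$ do not appear?

Both questions have been studied for decomposable forms, that is, for products of linear forms with complex coefficients. In 1933 Mahler \cite{M} obtained the asymptotic formula for irreducible binary forms, and in 1969 Ramachandra \cite{R} obtained it for certain norm forms of large degree. In 1972 Schmidt \cite{Sch1} determined the norm forms for which $N^*_F(m)$ is always finite, and in 1990 he conjectured \cite{Sch2} that they satisfy
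\begin{equation}\label{thunder}
N^*_F(m)\ll_{n,d}m^{n/d}.
\end{equation}
Here and below, subscripts list the quantities on which an implied constant may depend. In 2000 Evertse \cite{E1} proved \eqref{thunder} with a larger exponent. In 2001 Thunder \cite{Th1} proved \eqref{thunder} itself, along with the asymptotic formula, for each decomposable form such that $|F(\ba)|\le m$ has finitely many solutions for every $m$; see also \cite{Th2}. In 2024 Stewart \cite{St} allowed $F$ to have rational zeros. For decomposable forms of what he calls essentially finite type he showed that
\begin{equation}\label{stewart}
N^*_F(m)\ll_{n,d}m^{\frac1d+\frac{n-1}{d-d_F}},
\end{equation}
with $d_F$ as defined below.

When the factors of $F$ are not linear, the results known to us concern the location and the size of the solutions. In 1984 Laurent \cite{La} described the points of a subvariety of a torus which lie in a group of finite rank. Corvaja and Zannier \cite{CZ} in 2004, and Evertse and Ferretti \cite{EF} in 2008, extended the Subspace Theorem to polynomials of higher degree. If $F$ is a product of $q$ forms of equal degree in general position, their work gives $|F(\ba)|\ge(\max|a_i|)^{d(1-n/q)-\varepsilon}$ outside a proper subvariety. For fixed $F$ and $q>n^2$ this is strong enough for the solutions outside that subvariety to be counted by an elementary lattice point estimate, but it does not give \eqref{thunder}. Vojta's conjecture, a proof of which was announced in December 2026 \cite{OAI}, bounds the size of the solutions for a much wider class of forms. We make no use of it.

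Our aim is to answer both questions for forms with factors of any degree. Every form is a product of norms, and we fix a factorization
\begin{equation}\label{fact}
F=C\,N_{\K_1/\Q}(G^{(1)})\cdots N_{\K_l/\Q}(G^{(l)})=C\,G_1\cdots G_q .
\end{equation}
Here $C$ is rational, $G^{(j)}$ is a non-constant form with coefficients in a number field $\K_j$, and repetitions are allowed. Let $\sigma_1,\dots,\sigma_q$ be the homomorphisms of the algebra $\K=\K_1\times\dots\times\K_l$ into $\CC$, and let $I_j$ be the set of $i$ for which $\sigma_i$ factors through $\K_j$. Then $G_i=\sigma_i(G^{(j)})$ for $i$ in $I_j$. We put $d_i=\deg G_i$ and $\bG=(G_1,\dots,G_q)$. All the definitions which follow refer to \eqref{fact}.

By a zero of a form we always mean a non-trivial complex zero. Let $d_F$ be the largest value of $\sum_{i\in I}d_i$, where $I$ is a union, possibly empty, of some of the sets $I_1,\dots,I_l$ and the forms $G_i$ with $i$ in $I$ have a common zero. For linear $G_i$ this is the quantity in \eqref{stewart}. We shall assume that
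\begin{equation}\label{hyp}
d>n^2d_F .
\end{equation}
The principal case is $d_F=0$, which says that for each $j$ the conjugates of $G^{(j)}$ have no common zero. Then \eqref{hyp} places no restriction on $d$.

A unit $u$ of the ring of integers of $\K$ acts on $\CC^q$, multiplying the $i$-th coordinate by $\sigma_i(u)$. Following Schmidt \cite{Sch1}, we say that an integer point $\ba$ with $F(\ba)\ne0$ \emph{belongs to a family} if there is a unit $u$ of infinite order such that $u^\nu\bG(\ba)$ lies in $\bG(\CC^n)$ for every integer $\nu$. We call a non-zero point $\bx$ of $\CC^n$ \emph{simple} if every $\by$ in $\CC^n$ with $\bG(\by)=\bG(\bx)$ is proportional to $\bx$. Let $N'_F(m)$ be the number of solutions of \eqref{ineq} which belong to no family, and let $N''_F(m)$ be the number of these which are simple. A \emph{cone} is a Zariski closed set which is stable under multiplication by scalars.

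\begin{thm}\label{T1}
Let $F$ be a form with integer coefficients which satisfies \eqref{hyp}, and let $m$ be a positive integer. Then
$$
N''_F(m)\ll_{n,d}m^{n/d}.
$$
More generally, a cone of dimension $k$ and degree $\Delta$ contains $\ll_{n,d,\Delta}m^{k/d}$ of the points counted by $N''_F(m)$.
\end{thm}

We call $F$ \emph{degenerate} if some unit of infinite order maps $\bG(\CC^n)$ onto itself, and \emph{birational} if the simple points are Zariski dense in $\CC^n$.

\begin{thm}\label{T2}
There is a positive number $\delta=\delta(n,d)$ with the following property. Let $F$ be a non-degenerate form with integer coefficients which satisfies \eqref{hyp}, and let $m$ be a positive integer. Then $V_F\ll_{n,d}1$ and
\begin{equation}\label{asy1}
|N'_F(m)-V_Fm^{n/d}|\ll_F m^{n/d-\delta}.
\end{equation}
If in addition $F$ is birational then
\begin{equation}\label{asy2}
|N''_F(m)-V_Fm^{n/d}|\ll_{n,d}m^{n/d-\delta}.
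\end{equation}
On the other hand, a degenerate birational form which satisfies \eqref{hyp} has $V_F=\infty$.
\end{thm}

The solutions omitted in \eqref{asy1} and \eqref{asy2} lie on a hypersurface whose degree is bounded in terms of $n$ and $d$. When all points are simple we obtain the exact analogue of Schmidt's conjecture.

\begin{cor}\label{C3}
Suppose that \eqref{hyp} holds and that every non-zero point of $\CC^n$ is simple. Then the following are equivalent.

\textup{(i)} $N^*_F(m)$ is finite for every $m$.

\textup{(ii)} No integer point belongs to a family.

\textup{(iii)} $N^*_F(m)\ll_{n,d}m^{n/d}$.
\end{cor}

If the $G_i$ are linear and \eqref{hyp} holds then $\bG$ is injective. So Corollary \ref{C3} contains Thunder's bound, where $d_F=0$, and it lowers the exponent in \eqref{stewart} to $n/d$ under \eqref{hyp}. Some hypothesis is needed for non-linear factors. The form $(X_1^2+X_2^2-bX_3^2)^2+X_3^4$ is definite, so that (i) holds, yet the number of points at which it takes the value $1$ is unbounded as $b$ varies.

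\begin{cor}\label{C4}
Suppose that $G_1,\dots,G_q$ have the same degree and that one of the following holds.

\textup{(a)} $l=1$, $q>n$, the $G_i$ have no common zero, and either $q$ is prime or the Galois group acts doubly transitively on $\sigma_1,\dots,\sigma_q$.

\textup{(b)} No $n$ of the $G_i$ have a common zero, and either $l=1$ and $q\ge2n-1$, or $q>n^2(n-1)$.

Then
$$
|N^*_F(m)-V_Fm^{n/d}|\ll_F m^{n/d-\delta}.
$$
If every non-zero point is simple, the implied constant depends only on $n$ and $d$.
\end{cor}

For example, let $\omega_1,\dots,\omega_q$ be an integral basis of a number field $\K$, let $g_1,\dots,g_q$ be forms of the same degree with integer coefficients, and take
$$
F=N_{\K/\Q}(\omega_1g_1+\dots+\omega_qg_q).
$$
Then $d_F=0$ when the $g_i$ have no common zero, and the simple points are those at which the map $(g_1:\dots:g_q)$ from $\PP^{n-1}$ to $\PP^{q-1}$ is one-to-one. For general $g_i$ this map is birational onto its image if $q>n$. If $q\ge2n$ it is injective and (b) holds.

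Our results do not reach absolutely irreducible forms, which have $d_F=d$. We do not know whether Theorem \ref{T1} holds for $N'_F(m)$, and we have not made the constants explicit.

Thunder covers the solutions by convex bodies of small volume, and for this the factors must be linear. We keep his device, also used in \cite{St}, of rescaling the factors according to their values at a given point. It divides $\R^n$ into cells, and it attaches to each cell a rescaled copy of the variety $\bG(\CC^n)$. A theorem of Evertse, Schlickewei and Schmidt \cite{ESS}, applied much as in \cite{E2}, disposes of the cells for which this copy has large height compared with $\log m$. In the other cells we use a version of the determinant method of Bombieri and Pila \cite{BP}, Heath-Brown \cite{HB} and Salberger \cite{Sa}. The observation that this method improves as the height of the variety grows is taken from Heath-Brown \cite{HB}, Ellenberg and Venkatesh \cite{EV} and Walsh \cite{W}. The new steps are Lemma \ref{count}, a count of the right order which depends only logarithmically on the length of the cell, and Lemma \ref{coord}, which controls that length without reference to the coefficients of $F$.

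\section{Cones, relations and units}

In Sections 2 to 4 the implied constants, and the positive numbers $c_1,c_2,\dots$, depend only on $r$, $d$ and $\Delta$. We regard $\Qb$ as a subfield of $\CC$. For $\alpha$ in $\Qb$ let $\|\alpha\|$ be the largest absolute value of a conjugate of $\alpha$. The letter $\tau$ denotes an automorphism of $\Qb$, and $H^\tau$ is the result of applying it to the coefficients of a polynomial $H$. We write $h$ for the absolute logarithmic projective height, formed with the maximum norm at every place. The height of a polynomial is that of its vector of coefficients, and $h(\alpha)=h(1,\alpha)$.

The degree of a cone is the sum of the degrees of its components. A cone in $\CC^r$ is \emph{rational} if it is irreducible, of positive dimension and defined over $\Q$. The non-zero integer points of a cone of degree at most $\Delta$ lie in $\ll1$ rational subcones of degree $\ll1$. To see this, repeatedly replace a component which is not defined over $\Q$ by its intersection with a different conjugate, and apply B\'ezout's theorem.

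Let $Z$ be a rational cone in $\CC^r$ of dimension $k$ and degree at most $\Delta$. It is the set of common zeros of forms of degree at most $\Delta$, and its singular points lie in a proper subcone of degree $\ll1$. Let $A=\bigoplus A_j$ be its coordinate ring over $\Qb$ and put $A_{\le D}=\bigoplus_{j\le D}A_j$. Then
\begin{equation}\label{hilb}
\dim A_j\asymp(j+1)^{k-1},\qquad \dim A_{\le D}=\frac{\deg Z}{k!}D^k+O\big((D+1)^{k-1}\big).
\end{equation}
The upper bounds follow from Chardin's inequality $\dim A_j\le\binom{j+k-1}{k-1}\deg Z$, see \cite{Ch}. The lower bounds are clear if $Z=\CC^r$, and otherwise follow on projecting $Z$ birationally onto a hypersurface of the same degree.

Let $\bH=(H_1,\dots,H_q)$, with $q\le d$, be a tuple of forms over $\Qb$ of positive degrees $d_i\le d$ with no common zero on $Z$. Then $A$ is finite over $\Qb[\bH]$, and $\bH(Z)$ is an irreducible closed variety of dimension $k$. Choose a set $J$ of $k$ indices for which the $H_j$ with $j$ in $J$ are algebraically independent on $Z$, and give the variable $Y_i$ the weight $d_i$. For each $i$ outside $J$, the polynomials in $Y_i$ and the $Y_j$, $j\in J$, which vanish on $\bH(Z)$ are the multiples of one irreducible polynomial $P_i$. It is isobaric, and its weight is $\ll1$, as we see by comparing the number of monomials of a given weight with \eqref{hilb}. We call the $P_i$ the \emph{relations} of $\bH$ on $Z$ and put
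$$
h(Z,\bH)=\max_{i\notin J}h(P_i),
$$
with the value $0$ if $q=k$. Each $P_i$ involves $Y_i$. Therefore
\begin{equation}\label{comp}
\bH(Z)\ \text{is an irreducible component of the zero set of the relations.}
\end{equation}

\begin{lem}\label{unit}
Let $\mathfrak a$ be a non-zero fractional ideal of a number field $\mathbb L$. For each embedding $\sigma$ of $\mathbb L$ in $\CC$ let $b_\sigma$ be a positive number, with $b_{\overline\sigma}=b_\sigma$ and $\prod b_\sigma=N\mathfrak a$. Then there are a positive integer $g$ and a generator $\alpha$ of $\mathfrak a^g$ such that $b_\sigma/2\le|\sigma\alpha|^{1/g}\le2b_\sigma$ for all $\sigma$.
\end{lem}

\begin{proof}
Let $g$ be a multiple of the class number and let $\alpha$ generate $\mathfrak a^g$. By Dirichlet's unit theorem we may multiply $\alpha$ by a unit so that the numbers $\log|\sigma\alpha|-g\log b_\sigma$ are bounded in terms of $\mathbb L$ alone. Now take $g$ large.
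\end{proof}

In particular, let $\mathbf z$ be a non-zero vector with algebraic coordinates. Take for $\mathfrak a$ the ideal which they generate, put $b_\sigma=e^{-h(\mathbf z)}\max|\sigma z_i|$, and let $\gamma=\alpha^{-1/g}$. Then
\begin{equation}\label{scale}
\text{the numbers }\gamma z_i\text{ are algebraic integers with }\|\gamma z_i\|\le2e^{h(\mathbf z)}.
\end{equation}

\section{Integer points in a polynomial box}

We shall need a lower bound for the height of a graded piece of a principal ideal. The archimedean part of the proof is Szeg\H{o}'s argument for Toeplitz determinants.

\begin{lem}\label{minors}
Let $R=\bigoplus R_j$ be a polynomial ring over $\Qb$ in $k+1$ variables with positive integer weights, and put $n_j=\dim R_j$. Let $P$ be a non-zero element of $R_w$. Let $\pi_j$ be the vector of maximal minors, in the monomial bases, of multiplication by $P$ from $R_{j-w}$ to $R_j$, with $\pi_j=(1)$ if $n_{j-w}=0$. Then
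$$
h(\pi_j)\ge n_{j-w}\,h(P)-\big((k+1)w+1\big)n_j .
$$
\end{lem}

\begin{proof}
Put $N=n_{j-w}$, so that $N\le n_j$, and let $|\cdot|_v$ be the maximum norm at a place $v$. If $v$ is finite and $|P|_v=1$, then multiplication by $P$ stays injective over the residue field. Hence $|\pi_j|_v=|P|_v^N$ at every finite place.

Now embed the coefficients in $\CC$. The monomials are orthonormal on the unit torus. So the sum of the squared absolute values of the minors is the determinant of the Hermitian form $\int|P|^2|f|^2$ on $R_{j-w}\otimes\CC$. Let $f_1,\dots,f_N$ be an orthonormal basis which diagonalizes this form. On the torus $\sum|f_\nu|^2=N$, and by Jensen's inequality the logarithm of the determinant is
$$
\sum_\nu\log\int|P|^2|f_\nu|^2\ \ge\ \sum_\nu\int|f_\nu|^2\log|P|^2\ =\ 2N\log M(P),
$$
where $M(P)$ is the Mahler measure. We have $M(P)\ge2^{-(k+1)w}|P|_v$, see \cite[\S1.6]{BG}, and there are at most $2^{n_j}$ minors. The result follows on summing over the places.
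\end{proof}

\begin{lem}\label{count}
Let $Z$ and $\bH$ be as in Section 2 and let $s_1,\dots,s_r$ be linearly independent linear forms. Suppose that the $H_i$ and the $s_i$ have algebraic integer coefficients, that the $H_i$ with $i$ in a set $I$ have no common zero on $Z$, and that $H_{i_0}$ does not vanish identically on $Z$. Let $1\le B\le B'$, $\theta\ge1$ and $0\le\rho\le\theta$. Let $S$ be a set of integer points $\ba$ of $Z$ for which
\begin{align*}
\|H_i(\ba)\|&\le B^{d_i}\quad(i\in I), & \|H_i(\ba)\|&\le (B')^{d_i}\quad(1\le i\le q),\\
\|H_{i_0}(\ba)\|&\le(Be^{-\rho})^{d_{i_0}}, & \|s_i(\ba)\|&\le Be^\theta\quad(1\le i\le r).
\end{align*}
Then
$$
|S|\ll(B+\theta)^{k-1}\Big(\theta+\min\big(Be^{-\rho/k},\,B'e^{-c_1h(Z,\bH)}\big)\Big).
$$
\end{lem}

\begin{proof}
The set $S$ is finite and we may suppose that it is not empty. Put $\beta=r\max(d,\Delta)$. Call a form \emph{admissible} if it is a product of at most $\beta$ of the $s_i$ and any number of the $H_i$ with $i$ in $I$, repetitions being allowed. The equations of $Z$ and the $H_i$ with $i$ in $I$ have no common zero. By Macaulay's bound, see \cite{Lz}, they generate an ideal which contains every form of degree greater than $\beta$. It follows by induction on $j$ that the admissible forms of degree $j$ span $A_j$. Each such form $f$ satisfies
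\begin{equation}\label{adm}
\|f(\ba)\|\le B^je^{\beta\theta}\qquad(\ba\in S).
\end{equation}

\emph{A determinant.} Let $g(j)$ be the greatest common divisor of the products $\alpha_1!\cdots\alpha_r!$ with $\alpha_1+\dots+\alpha_r=j$. For every prime power $Q$ we have $\sum\lfloor\alpha_i/Q\rfloor\ge\lfloor j/Q\rfloor-(r-1)$. So $j!$ divides $g(j)\operatorname{lcm}(1,\dots,j)^{r-1}$, and $g(j)\ge(j/4^r)^j$.

Let $f$ be a form of degree $j$ with algebraic integer coefficients. Replace each of its monomials $\prod X_i^{\alpha_i}$ by $\prod\alpha_i!\binom{X_i}{\alpha_i}$. This changes $f$ by a polynomial of degree less than $j$, and the values of the new polynomial on $\Z^r$ are divisible by $g(j)$.

Now let $f_1,\dots,f_N$ be forms with algebraic integer coefficients, of degrees $j_1,\dots,j_N$. Suppose that for each $\nu$ every polynomial of degree less than $j_\nu$ agrees on $S$ with a linear combination of the $f_\mu$ with $j_\mu<j_\nu$. Row operations then show that, for $\ba_1,\dots,\ba_N$ in $S$,
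$$
\Theta=\frac{\det(f_\nu(\ba_\mu))}{g(j_1)\cdots g(j_N)}
$$
is an algebraic integer. If $\|f_\nu(\ba)\|\le U_\nu$ on $S$, Hadamard's inequality gives
\begin{equation}\label{det}
\log\|\Theta\|\le\frac N2\log N+\sum_\nu\log U_\nu+\sum_\nu j_\nu\log\frac{4^r}{j_\nu},
\end{equation}
where terms of the last sum with $j_\nu=0$ are zero. If $\Theta\ne0$ the left side is non-negative.

\emph{Interpolation on $S$.} Let $\phi(y)$ be the dimension of the space of functions on $S$ given by polynomials of degree at most $y$. Take $N=|S|$. Choose admissible forms, one degree at a time, which give a basis of the space of all functions on $S$ and satisfy the condition above. Then $\Theta\ne0$. Let $\omega$ be the mean of the $j_\nu$. By \eqref{adm}, \eqref{det} and the convexity of $x\log x$,
$$
\omega\log\frac{\omega}{4^rB}\le\frac12\log N+\beta\theta .
$$
At least half of the $j_\nu$ are at most $2\omega$, so $N\le2\phi(2\omega)\ll(\omega+1)^k$. If $\omega\ge4^{r+1}B$ we deduce that $\omega\ll\log\omega+\theta$. Thus in all cases
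\begin{equation}\label{reg}
|S|\le2\phi(2\omega),\qquad\omega\ll B+\theta .
\end{equation}

\emph{An auxiliary polynomial.} Let $D$ be an integer which is at least $\theta$ and at least twice the weight of each relation. Suppose that no non-zero element of $A_{\le D}$ vanishes on $S$. We claim that
\begin{equation}\label{Dbound}
D\ll Be^{-\rho/k}\qquad\text{and}\qquad D\ll B'e^{-c_1h(Z,\bH)}.
\end{equation}
This time take $N=\dim A_{\le D}$, and fix $N$ points of $S$ which impose independent conditions on $A_{\le D}$. If the $f_\nu$ make up bases of $A_0,\dots,A_D$ then $\Theta$ is a non-zero algebraic integer. Put $\Sigma=\sum_{j\le D}j\dim A_j$. By \eqref{hilb} we have $N\ll D^k$, $\Sigma\asymp D^{k+1}$ and
$$
\Sigma=\frac{k\deg Z}{(k+1)!}D^{k+1}+O(D^k).
$$
Since $j\log(D/j)\le D$, inequality \eqref{det} becomes
\begin{equation}\label{det2}
\log\|\Theta\|\le\sum_\nu\log U_\nu-\Sigma\log D+O(\Sigma).
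\end{equation}

First choose bases adapted to the filtration of $A$ by the ideals $H_{i_0}^pA$, each element being $H_{i_0}^p$ times an admissible form for some $p\ge0$. As $A$ is a domain, the sum of the degrees of these powers of $H_{i_0}$ is
$$
d_{i_0}\sum_{p\ge1}\dim A_{\le D-pd_{i_0}}=\frac\Sigma k+O(D^k).
$$
Because $\rho\le\theta\le D$, we may take $\sum\log U_\nu=\Sigma(\log B-\rho/k)+O(\Sigma)$. The first part of \eqref{Dbound} now follows from \eqref{det2}. If $q=k$ it implies the second part.

Suppose that $q>k$. Let $P$ be a relation of greatest height, $w$ its weight and $R$ the polynomial ring in its $k+1$ variables. We use the notation of Lemma \ref{minors}. Substitution of $\bH$ embeds $R_j/PR_{j-w}$ in $A_j$. Fix admissible forms which give a basis of the quotient of $A_j$ by this subspace. For each $j\le D$ adjoin to them any set $M_j$ of $n_j-n_{j-w}$ monomials of $R_j$, evaluated at $\bH$. Let $\Theta_M$ be the resulting value of $\Theta$, where $M=(M_0,\dots,M_D)$. It is zero unless we have chosen bases, so it is always an algebraic integer. By \eqref{adm} and \eqref{det2},
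$$
\log\|\Theta_M\|\le\Sigma\log(B'/D)+O(\Sigma),
$$
and the right side is therefore an upper bound for the height of the non-zero vector $(\Theta_M)_M$.

In the top exterior power of $R_j/PR_{j-w}$, the exterior product of the elements of $M_j$ is, up to sign, a fixed generator times the coordinate of $\pi_j$ indexed by the complement of $M_j$. So, apart from signs, $(\Theta_M)_M$ is proportional to $\pi_0\otimes\dots\otimes\pi_D$, and its height is $\sum h(\pi_j)$. Since $D\ge2w$, both $\sum_{j\le D}n_{j-w}$ and $\sum_{j\le D}n_j$ have order $D^{k+1}$. Lemma \ref{minors} gives
$$
\sum_{j\le D}h(\pi_j)\ge c_1\Sigma\,h(P)-O(\Sigma),
$$
and this completes the proof of \eqref{Dbound}.

It follows that some non-zero element of $A_{\le D}$ vanishes on $S$, for a positive integer $D$ with
$$
D\ll\theta+\min\big(Be^{-\rho/k},B'e^{-c_1h(Z,\bH)}\big).
$$
Its multiples vanish on $S$ as well. Hence $\phi(y)\le\dim A_{\le y}-\dim A_{\le y-D}\ll D(y+1)^{k-1}$, and the lemma follows from \eqref{reg}.
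\end{proof}

\section{A choice of coordinates}

To obtain bounds which are uniform in $F$ we must find linear forms $s_i$ for which $\theta$ is small. We say that $\bH$ is \emph{birational on} $Z$ if, for a Zariski dense set of $\bx$ in $Z$, every $\by$ in $Z$ with $\bH(\by)=\bH(\bx)$ is proportional to $\bx$. We say that $Z$ is \emph{saturated} if it spans $\CC^r$, and if every rational function on $Z$ which is homogeneous of degree one and integral over $A$ is a linear form. The whole space $\CC^r$ is saturated.

\begin{lem}\label{coord}
Let $Z$ and $\bH$ be as in Section 2, with $Z$ saturated and $\bH$ birational on $Z$. Put $t=1+h(Z,\bH)$. There are $r$ linearly independent linear forms $s$ over $\Qb$, each of which satisfies on $Z$ an equation
\begin{equation}\label{monic}
s^p+Q_1(\bH)s^{p-1}+\dots+Q_p(\bH)=0 .
\end{equation}
Here $p\le c_2$, the polynomial $Q_j$ is isobaric of weight $j$, and its coefficients are algebraic integers $\alpha$ with $\|\alpha\|\le e^{c_2t}$.
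\end{lem}

\begin{proof}
It is enough to find equations \eqref{monic} with $p\le c$ whose vectors of coefficients, the leading $1$ included, have height at most $ct$, for some $c=c(r,d,\Delta)$. Indeed we may then apply \eqref{scale} to such a vector and replace $s$ by $\gamma s$, which multiplies $Q_j$ by $\gamma^j$.

Suppose that there is no such $c$. For each positive integer $\nu$ take a pair $(Z_\nu,\bH_\nu)$ for which $c=\nu$ fails, and let $t_\nu$ be its value of $t$. We pass to a limit by a device from non-standard arithmetic, compare \cite{RR}. Let $\Omega$ be the ultrapower of $\Qb$ with respect to a non-principal ultrafilter on the positive integers. Let $\Omega_0$ consist of the classes of sequences $(\alpha_\nu)$ with $h(\alpha_\nu)/t_\nu$ bounded. The usual bounds for the heights of sums, products and roots of polynomials show that $\Omega_0$ is an algebraically closed subfield of $\Omega$.

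Normalize each relation so that one coefficient is $1$. The equations of $Z_\nu$, the forms $\bH_\nu$ and their relations are bounded in number and in degree. They therefore define a cone $Z$ in $\Omega^r$, forms $\bH$ over $\Omega$, and polynomials $P_i$ over $\Omega_0$. By \L o\'s's theorem $Z$ is irreducible and saturated, $\bH$ has no common zero on $Z$ and is birational on $Z$, and the $P_i$ are its relations. In each case a failure would be witnessed by finitely many polynomials or points over $\Omega$, and so would give a failure for almost all $\nu$.

By \eqref{comp} the variety $\bH(Z)$ is defined over $\Omega_0$. Let $\mathcal V$ be the normalization of the corresponding weighted projective variety $\operatorname{Proj}\Omega_0[\bH]$. Write $\PP Z$ for the projective variety defined by $Z$. The map from $\PP Z$ to $\operatorname{Proj}\Omega[\bH]$ is finite, and its fibres over a dense set are single points. So it is birational, and $\mathcal V_\Omega$ is the normalization of $\PP Z$. Let $\mathcal L$ be the pull-back to $\mathcal V_\Omega$ of the hyperplane bundle of $\PP Z$.

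Let $f$ be the least common multiple of the $d_i$. The sections $H_i^{f/d_i}$ generate $\mathcal L^f$, and the finite morphism to $\PP^{q-1}$ which they determine is defined over $\Omega_0$. So $\mathcal L^f$, together with these sections, comes from a line bundle $\mathcal M$ on $\mathcal V$. In characteristic zero multiplication by $f$ is unramified on the Picard scheme of $\mathcal V$, for which see \cite{Kl}. Its fibre over $\mathcal M$ is thus a discrete set of $\Omega_0$-points. Hence $\mathcal L$ comes from a line bundle $\mathcal L_0$ on $\mathcal V$ with $\mathcal L_0^f\cong\mathcal M$. The two resulting identifications of $\mathcal L^f$ with $\mathcal M_\Omega$ differ by a scalar. We make it $1$ by rescaling the isomorphism between $\mathcal L$ and $(\mathcal L_0)_\Omega$.

The ring $\bigoplus_{j\ge0}H^0(\mathcal V,\mathcal L_0^j)$ is finite over the $\Omega_0$-algebra generated by the $H_i^{f/d_i}$. So each member $s$ of a basis of $H^0(\mathcal V,\mathcal L_0)$ satisfies an equation \eqref{monic} with coefficients in $\Omega_0$. Regarded as a rational function of degree one on $Z$, it is a linear form, because $Z$ is saturated. These sections are also a basis of $H^0(\mathcal V_\Omega,\mathcal L)$, which contains all the linear forms. We have thus found $r$ independent linear forms which satisfy equations \eqref{monic} over $\Omega_0$. By \L o\'s's theorem and the definition of $\Omega_0$, a single value of $c$ serves for infinitely many of the pairs $(Z_\nu,\bH_\nu)$. This is a contradiction.
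\end{proof}

The conjugates of \eqref{monic} also hold on $Z$, since $Z$ is defined over $\Q$. So for every $\tau$ and every $\bx$ in $Z$,
\begin{equation}\label{ssize}
|s^\tau(\bx)|\le e^{c_3t}\max_i|H_i^\tau(\bx)|^{1/d_i}.
\end{equation}

\section{Division into cells}

We now return to a form $F$ which satisfies \eqref{hyp}. As $d_F<d$, the forms $G_1,\dots,G_q$ have no common zero. Let $\mathfrak a_j$ be the ideal of $\K_j$ generated by the coefficients of $G^{(j)}$. By Gauss's lemma $F_j=N_{\K_j/\Q}(G^{(j)})/N\mathfrak a_j$ has coprime integer coefficients, and $F=C_0F_1\cdots F_l$ with $C_0$ a non-zero integer.

A \emph{cell} is a non-empty set
$$
\cC=\{\bx\in\R^n: v_i\le\log|G_i(\bx)|<v_i+1\ \text{ for }i=1,\dots,q\}
$$
with integers $v_1,\dots,v_q$. The cells are bounded, and they partition the set of real points where $F\ne0$. In each cell fix a point $\by$ and put
$$
B_j=|F_j(\by)|^{1/\deg F_j},\qquad B=B(\cC)=\prod_{j=1}^lB_j^{(\deg F_j)/d}.
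$$
Let $B_-$ and $B_+$ be the least and the greatest of the $B_j$. If $\cC$ contains a real solution of \eqref{ineq} then $B\le em^{1/d}$. If $\cC$ contains an integer point then $B_-\ge1/e$, and so $B\ge1/e$ and $B_+\ll_d B^d$.

Apply Lemma \ref{unit} to $\mathfrak a_j$ and the numbers $|G_i(\by)|B_j^{-d_i}$, $i\in I_j$, whose product is $N\mathfrak a_j$. Let $\gamma_i$ be a $g$-th root of $\sigma_i\alpha$ and put
$$
H_i=G_i/\gamma_i .
$$
The forms $H_i$ depend on the cell and have algebraic integer coefficients. Define $\tau(i)$ by $\tau\sigma_i=\sigma_{\tau(i)}$. Then $G_i^\tau=G_{\tau(i)}$ and $|\tau\gamma_i|=|\gamma_{\tau(i)}|$. So for all $\tau$,
\begin{equation}\label{box}
|H_i^\tau(\bx)|\le(6B_j)^{d_i}\qquad(\bx\in\cC,\ i\in I_j).
\end{equation}

Fix a rational cone $Z$ in $\CC^n$ of dimension $k$ and degree at most $\Delta$. From now on constants depend only on $n$, $d$ and $\Delta$ unless we say otherwise. Let the $P_i$ be the relations of $\bG$ on $Z$ for some fixed choice of $J$. The relations of $\bH$ are then the $P_i(\gamma_1Y_1,\dots,\gamma_qY_q)$. We put
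$$
t=t(\cC)=1+h(Z,\bH)+\log(B_+/B_-).
$$

Call $Z$ \emph{degenerate} if a unit of infinite order maps $\bG(Z)$ onto itself. Let $\mathcal E$ be the set of differences of the exponent vectors of two monomials which occur in the same $P_i$. For $\lambda$ in $\Z^q$ write $u^\lambda=\prod\sigma_i(u)^{\lambda_i}$. If $u^\lambda=1$ for all $\lambda$ in $\mathcal E$, then $u$ preserves the zero set of the relations, and by \eqref{comp} a power of $u$ preserves $\bG(Z)$. Therefore, when $Z$ is not degenerate,
\begin{equation}\label{nondeg}
\text{each unit $u$ of infinite order has $u^\lambda\ne1$ for some $\lambda$ in $\mathcal E$.}
\end{equation}

\begin{lem}\label{cells}
Suppose that $Z$ is not degenerate. For any two cells $\cC$ and $\cC'$, given by integers $v_i$ and $v_i'$, we have
\begin{equation}\label{compare}
\Big|v_i-v'_i-d_i\log\frac{B(\cC)}{B(\cC')}\Big|\ll t(\cC)+t(\cC')\qquad(1\le i\le q).
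\end{equation}
In particular, for each integer $b$ and each $T\ge1$ there are $\ll T^q$ cells with $b\le\log B<b+1$ and $t\le T$.
\end{lem}

\begin{proof}
Let $\mathbb L$ be the compositum of the fields $\sigma_i(\K)$. Its degree is at most $d!$. Let $W$ be the real span of the vectors $(\log|\sigma_iu|)_i$, where $u$ runs over the units of $\K$. Define a linear map $\Psi$ on $W$ by
$$
\Psi(\mathbf w)=\Big(\sum_i\lambda_iw_{\tau(i)}\Big)_{\lambda\in\mathcal E,\ \tau\in\operatorname{Gal}(\mathbb L/\Q)} .
$$
It sends the vector of $u$ to $(\log|\tau(u^\lambda)|)_{\lambda,\tau}$. In the bases given by fundamental units of $\K$ and of $\mathbb L$ it therefore has an integer matrix. If it had a non-zero kernel, there would be a unit $u$ of infinite order with every $u^\lambda$ a root of unity, and a power of $u$ would contradict \eqref{nondeg}. So $\Psi$ is injective.

By Dirichlet's theorem $W$ is determined by the sets $I_j$ and the action of complex conjugation on the indices. Hence there are $\ll1$ possibilities for the pair $(W,\Psi)$. It follows that $|\mathbf w|\ll|\Psi(\mathbf w)|$ on $W$, in the maximum norm.

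Put $\eta_i=\gamma_i/\gamma'_i$ and $w_i=\log|\eta_i|$. A power of $\eta=(\eta_1,\dots,\eta_q)$ is the vector of conjugates of a unit of $\K$, so $\mathbf w$ lies in $W$. For $\lambda$ in $\mathcal E$, the number $\eta^\lambda$ is a ratio of two coefficients of a relation of $\bH$, divided by the corresponding ratio for $\bH'$. So $h(\eta^\lambda)\le t(\cC)+t(\cC')$. A power of $\eta^\lambda$ lies in $\mathbb L$, whence $\big|\log|\tau(\eta^\lambda)|\big|\le d!\,h(\eta^\lambda)$ for every automorphism $\tau$ of $\Qb$. Thus $|\mathbf w|\ll t(\cC)+t(\cC')$. Since $v_i=\log|\gamma_i|+d_i\log B+O(t)$, we obtain \eqref{compare}.
\end{proof}

We record two consequences for non-degenerate $Z$. Group the cells by the integer parts of $\log B$ and of $t$. For $M\ge1$, $T\ge0$ and $\kappa>0$ this gives
\begin{equation}\label{sum}
\sum_{B(\cC)\le eM,\ t(\cC)>T}B^ke^{-\kappa t}\ll_{n,d,\Delta,\kappa}M^ke^{-\kappa T/2}.
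\end{equation}
Next, $\max|x_i|\ll_F\max|G_i(\bx)|^{1/d_i}$ because the $G_i$ have no common zero. Keeping $\cC'$ fixed in \eqref{compare}, we find that
\begin{equation}\label{crude}
\max|x_i|\ll_{F,Z}Be^{c_4t}\qquad(\bx\in\cC).
\end{equation}

\section{An application of the Subspace Theorem}

In 2002 Evertse, Schlickewei and Schmidt derived the following result from the absolute Subspace Theorem.

\begin{lem}\label{ess}
Let $N\ge2$ and let $\Gamma$ be a subgroup of $(\Qb^*)^N$ of finite rank $R$. Consider the points $(x_1z_1,\dots,x_Nz_N)$ with $\bx$ in $\Gamma$ and $\mathbf z$ in $(\Qb^*)^N$ for which
$$
x_1z_1+\dots+x_Nz_N=1,\qquad h(1,\mathbf z)\le N^{-1}\exp(-(4N)^{3N})\,(1+h(1,\bx)).
$$
They lie in at most $\exp((5N)^{3N}(R+1))$ proper linear subspaces of $\Qb^N$.
\end{lem}

\begin{proof}
See \cite[Theorem 2.1]{ESS}.
\end{proof}

\begin{lem}\label{large}
There is a proper subcone $Z'$ of $Z$, of degree $\ll1$, which contains the singular points of $Z$ and has the following property. Every cell which contains an integer point of $Z\setminus Z'$ satisfies $t\ll\log8B$.
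\end{lem}

\begin{proof}
Let $\ba$ be an integer point of $Z$ in a cell $\cC$. Then $\log8B\ge1$ and $\log(B_+/B_-)\ll\log8B$. By \eqref{box} the $H_i(\ba)$ are non-zero algebraic integers of height $\ll\log8B$.

Let $P=\sum_{\nu=0}^Np_\nu Y^{\mu_\nu}$ be one of the relations of $\bG$ on $Z$, with all $p_\nu\ne0$. For $\nu=1,\dots,N$ put
$$
x_\nu=-\frac{p_\nu}{p_0}\gamma^{\mu_\nu-\mu_0},\qquad z_\nu=\bH(\ba)^{\mu_\nu-\mu_0}.
$$
Then $\sum x_\nu z_\nu=1$ and $h(1,\mathbf z)\ll\log8B$, while $h(1,\bx)$ is the height of the corresponding relation of $\bH$. If $N=1$ this height equals $h(z_1)$, and so it is $\ll\log 8B$.

Let $N\ge2$. When the cell changes, $\gamma_i$ is multiplied by a root of a unit of $\mathbb L$. So $\bx$ lies in a group of rank $\ll1$ which does not depend on the cell. By Lemma \ref{ess}, either $h(1,\bx)\ll\log8B$, or $\bG(\ba)$ is a zero of one of $\ll1$ non-zero polynomials $\sum_{\nu=1}^Np'_\nu Y^{\mu_\nu}$ which do not depend on $\ba$. Such a polynomial has the same weight as $P$ and lacks the monomial $Y^{\mu_0}$. It is therefore not a multiple of $P$, and it defines a proper subcone of $Z$ of degree $\ll1$. Let $Z'$ be the union of these subcones, over all the relations, together with the singular locus.
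\end{proof}

\section{Solutions in one cell}

\begin{lem}\label{one}
There is a positive number $\kappa=\kappa(n,d,\Delta)$ such that the following holds when $Z$ is not degenerate. Each cell contains
$$
\ll B^ke^{-\kappa t}
$$
integer points of $Z\setminus Z'$. The implied constant depends only on $n$, $d$ and $\Delta$ if $\bG$ is birational on $Z$, and on $F$ and $Z$ in general. Further, if $Z=\CC^n$ then each cell has volume $\ll_{n,d}B^ne^{-\kappa t}$.
\end{lem}

\begin{proof}
Let $B_0$ be the least of the numbers $B_1,\dots,B_l$ for which the forms $G_i$ with $i$ in $I=\bigcup_{B_j\le B_0}I_j$ have no common zero. Put
$$
\rho_-=\log(B_0/B_-),\quad\rho_+=\log(B_+/B_0),\quad h=h(Z,\bH),
$$
$$
E=\min\big(B_0e^{-\rho_-/k},\,B_+e^{-c_1h}\big).
$$
Here $c_1$ is chosen so that Lemma \ref{count} holds for all $r\le n+\Delta$. The $F_j$ with $B_j<B_0$ have total degree at most $d_F$. Hence
$$
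\log B\ge\log B_0-\frac{d_F}d\rho_-+\frac1d\rho_+ .
$$
By \eqref{hyp} we have $1/k-kd_F/d\ge1/(nd)$. Therefore
$$
B_0^{k-1}E\le B^k\min\big(e^{-(\rho_-+\rho_+)/(nd)},\,e^{k(\rho_-+\rho_+)-c_1h}\big).
$$
Use the first term of the minimum if $\rho_-+\rho_+\ge c_1h/(2k)$, and the second otherwise. Since $t=1+h+\rho_-+\rho_+$, we obtain for small $\kappa$
\begin{equation}\label{gain}
B_0^{k-1}E\ll B^ke^{-\kappa t}.
\end{equation}

Let $S$ be the set of integer points of $Z\setminus Z'$ in the cell, and suppose that it is not empty. In view of \eqref{box} we shall apply Lemma \ref{count} with $6B_0$, $6B_+$ and $\rho_-$ in place of $B$, $B'$ and $\rho$. We take $i_0$ in a set $I_j$ with $B_j=B_-$. It remains to choose the $s_i$. In the general case we take the coordinates, and by \eqref{crude} we may take $\theta\ll_{F,Z}t$.

Suppose that $\bG$ is birational on $Z$. Take a $\Q$-basis of the elements of degree one in the integral closure of $\Q[Z]$. It defines a map from the non-singular part of $Z$ to some $\CC^r$. The closure $\tilde Z$ of the image is a saturated rational cone, and there is a linear map $\pi$, defined over $\Q$, which sends $\tilde Z$ finitely and birationally onto $Z$. So $\deg\tilde Z=\deg Z$, and $r\le\Delta+k-1$ because $\tilde Z$ spans $\CC^r$. The forms $\bH\circ\pi$ are birational on $\tilde Z$ and have the same relations as $\bH$. Let $s_1,\dots,s_r$ be given by Lemma \ref{coord} and put
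$$
\Lambda=\{\by\in\Q^r:\ \pi(\by)\in\Z^n\text{ and each }s_i(\by)\text{ is an algebraic integer}\}.
$$
This is a lattice of rank $r$. The points of $S$ are non-singular, so they lift to rational points of $\tilde Z$, and these lie in $\Lambda$ by \eqref{monic}. In coordinates given by a basis of $\Lambda$, the forms $s_i$ and $H_i\circ\pi$ have algebraic integer coefficients. By \eqref{ssize} and \eqref{box}, Lemma \ref{count} applies on $\tilde Z$ with $\theta\ll t$.

In either case, since $E\le B_0$,
$$
|S|\ll(B_0+t)^{k-1}(t+E)\ll B_0^{k-1}E+t(B_0+t)^{k-1}.
$$
The first term is covered by \eqref{gain}. As $B_-\ge1/e$ we have $B_0\ll B^{d/(d-d_F)}$, and \eqref{hyp} gives $(k-1)d/(d-d_F)\le k-1/2$. Also $t\ll\log8B$ by Lemma \ref{large}. So the second term is $\ll B^{k-1/4}$, and this is $\ll B^ke^{-\kappa t}$ if $\kappa$ is small enough.

Finally let $Z=\CC^n$ and let $\cC$ be any cell. For large $y$ apply Lemma \ref{count} to the integer points of $y\cC$, with $6yB_0$, $6yB_+$ and $\rho_-$, and with the coordinates as the $s_i$. Since $\cC$ is bounded, $\theta$ may be taken independent of $y$. Divide by $y^n$ and let $y$ tend to infinity. We find that $\cC$ has volume $\ll B_0^{n-1}E$, and \eqref{gain} applies.
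\end{proof}

\section{Proof of Theorem 1}

We prove the second assertion by induction on $k$. The case $k=0$ is trivial, and the first assertion is the case of the cone $\CC^n$. By the remark in Section 2 it suffices to treat a rational cone $Z$ of dimension $k$.

If $Z$ is degenerate then every solution of \eqref{ineq} on $Z$ belongs to a family, and there is nothing to count. So suppose that it is not degenerate.

The simple points of $Z$ are defined by a first order formula whose length is bounded in terms of $n$, $d$ and $\Delta$. By elimination of quantifiers they form a Boolean combination of $\ll1$ hypersurfaces of degree $\ll1$. If they are not dense in $Z$, they therefore lie in a cone of smaller dimension and of degree $\ll1$, and the inductive hypothesis applies.

If they are dense then $\bG$ is birational on $Z$. Put $M=m^{1/d}$. The solutions of \eqref{ineq} lie in cells with $B\le eM$. By Lemma \ref{one} and \eqref{sum} with $T=0$, there are $\ll M^k$ solutions on $Z\setminus Z'$. The inductive hypothesis applies to $Z'$, and the theorem follows.

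If we use the general case of Lemma \ref{one} and ignore simplicity, the same induction shows that for any cone $Z$ of dimension $k$,
\begin{equation}\label{variant}
Z\text{ contains}\ll_{F,Z}m^{k/d}\text{ of the points counted by }N'_F(m).
\end{equation}

\section{Proof of Theorem 2}

Take $Z=\CC^n$ and $M=m^{1/d}$, and suppose that $F$ is not degenerate. Lemma \ref{one} and \eqref{sum}, with $M=1$ and $T=0$, show that the cells with $B\le e$ have total volume $\ll_{n,d}1$. In particular $V_F\ll_{n,d}1$.

We prove \eqref{asy1} and \eqref{asy2} together. Implied constants may depend on $F$ in the first case, and only on $n$ and $d$ in the second.

Let $\ba$ belong to a family with unit $u$. By \eqref{nondeg} there is a relation $P=\sum p_\mu Y^\mu$ in which the numbers $u^\mu$ are not all equal. We have $\sum p_\mu\bG(\ba)^\mu(u^\mu)^\nu=0$ for all integers $\nu$. By Vandermonde's determinant, a non-empty proper subsum of $P$ vanishes at $\bG(\ba)$. Such a subsum is not a multiple of $P$. So the points which belong to a family lie in a proper cone of degree $\ll_{n,d}1$. If $F$ is birational then the same is true of the points which are not simple, by elimination of quantifiers as in Section 8. Let $Z''$ be the union of $Z'$ and the first of these cones in the case of \eqref{asy1}, and of $Z'$ and both cones in the case of \eqref{asy2}.

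Every solution of \eqref{ineq} outside $Z''$ is to be counted. By \eqref{variant} or by Theorem \ref{T1}, the solutions on $Z''$ which are to be counted number $\ll M^{n-1}$. It is therefore enough to estimate the number of integer points of
$$
\mathcal R=\{\bx\in\R^n\setminus Z'':0<|F(\bx)|\le m\},
$$
a set of volume $V_FM^n$.

We claim that each cell is contained, after a change of variables in $\operatorname{GL}_n(\Z)$, in a cube
\begin{equation}\label{cube}
\max|x_i|\ll Be^{c_5t},
\end{equation}
with $c_5=c_5(n,d)$. In the first case this is \eqref{crude}. In the second case apply Lemma \ref{coord} to $\CC^n$ and put $\Phi(\bx)=\max_{i,\tau}|s_i^\tau(\bx)|$. This is a norm on $\R^n$. It is at least $1$ at every non-zero integer point, because the $s_i$ take algebraic integer values there. In the coordinates given by a reduced basis of $\Z^n$ for this norm we therefore have $\max|x_i|\ll_n\Phi(\bx)$. Now \eqref{cube} follows from \eqref{ssize} and \eqref{box}.

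Put $T=1+(\log M)/(2nc_5)$, and divide the cells which meet $\mathcal R$ into three classes. Those with $B<1/e$ contain no integer points and have total volume $\ll1$. Those with $B\ge 1/e$ and $t>T$ have total volume $\ll M^ne^{-\kappa T/2}$, by Lemma \ref{one} and \eqref{sum}, and the same bound holds for the number of integer points of $\mathcal R$ in them. By Lemma \ref{cells} there remain $\ll(\log8M)^{q+1}$ cells $\cC$.

For each of these, every line meets $\cC\cap\mathcal R$ in $\ll1$ intervals. We compare sums with integrals one variable at a time, as in \cite{Da}. By \eqref{cube}, the number of integer points of $\cC\cap\mathcal R$ differs from its volume by
$$
\ll(Me^{c_5T})^{n-1}\ll M^{n-1/2}.
$$
The total error is thus
$$
\ll M^{n-\kappa/(4nc_5)}+M^{n-1/2}(\log8M)^{q+1},
$$
which proves \eqref{asy1} and \eqref{asy2}.

Suppose finally that $F$ is birational and that a unit $u$ of infinite order preserves $\bG(\CC^n)$. Then $u$ acts on $\operatorname{Proj}\CC[\bG]$, hence on its normalization $\PP^{n-1}$, by a matrix $U$ in $\operatorname{GL}_n(\CC)$. Let $f$ be the least common multiple of the $d_i$. The rational function
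$$
\Big(\frac{G_i(U\bx)}{\sigma_i(u)G_i(\bx)}\Big)^{f/d_i}
$$
is independent of $i$. It has no poles on $\PP^{n-1}$, so it is constant, and we scale $U$ to make the constant $1$. After replacing $U$ and $u$ by their $f$-th powers we have $\bG(U\bx)=u\bG(\bx)$.

The complex conjugate $\overline U$ satisfies the same identity. As the simple points are dense, $U^{-1}\overline U$ is a scalar, and its $f$-th power is $1$. So $U^f$ is real. It preserves $|F|$, and its powers are unbounded because $|\sigma_i(u)|>1$ for some $i$. If $V_F$ were finite then $|\det U^f|=1$. Applying powers of $U^f$ to a small ball, we would find in the region $|F|\le1$ arbitrarily thin ellipsoids of a fixed volume. These meet any given ball in a set of arbitrarily small volume, which is impossible when $V_F$ is finite.

\section{Proofs of Corollaries 3 and 4}

In Corollary \ref{C3}, (ii) implies (iii) by Theorem \ref{T1}, and (iii) implies (i). Suppose that $\ba$ belongs to a family, so that $u^\nu\bG(\ba)=\bG(\bx_\nu)$ for all $\nu$. Each coordinate function is integral over $\Qb[\bG]$. Hence there is a positive integer $D$ such that all the points $D\bx_\nu$ have algebraic integer coordinates. For every $\tau$ we have $\bG(\tau\bx_\nu)=\bG(\bx_\nu)$. As $\bx_\nu$ is simple, $\bx_\nu=\xi_\nu\mathbf b_\nu$ with $\mathbf b_\nu$ a primitive integer point, and then $D\xi_\nu$ is an algebraic integer. From $\xi_\nu^dF(\mathbf b_\nu)=\pm F(\ba)$ we see that $(D\xi_\nu)^d$ is a non-zero rational integer. So
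$$
0<|F(\mathbf b_\nu)|\le D^d|F(\ba)| .
$$
If $\mathbf b_\nu=\mathbf b_\mu$ then $\xi_\nu/\xi_\mu$ is a root of unity, so $u^{\nu-\mu}$ has finite order and $\nu=\mu$. Thus (i) fails, and Corollary \ref{C3} is proved.

In Corollary \ref{C4} either $d_F=0$, or $d_F\le(n-1)d/q<d/n^2$. So \eqref{hyp} holds. By Theorem \ref{T2} it suffices to show that no integer point belongs to a family, since this also shows that $F$ is not degenerate. Suppose that $\ba$ belongs to a family with unit $u$.

In case (a) the Galois module $\Q^q/\Q(1,\dots,1)$ is irreducible. The vectors $\lambda$ for which $u^\lambda$ is a root of unity span a proper submodule of $\Q^q$ which contains $(1,\dots,1)$. They are therefore multiples of $(1,\dots,1)$. Since $q>n$, some non-zero homogeneous polynomial $\sum p_\mu Y^\mu$ vanishes on $\bG(\CC^n)$. Its monomials give distinct numbers $u^\mu$. By Vandermonde's determinant each term $p_\mu\bG(\ba)^\mu$ is zero, contrary to $F(\ba)\ne0$.

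In case (b) let $I^+$ and $I^-$ be the sets of $i$ for which $|\sigma_i(u)|$ is greatest and least respectively. They are disjoint, by Kronecker's theorem. Scale $u^\nu\bG(\ba)$ to have length $1$, and take limit points as $\nu$ tends to $+\infty$ and to $-\infty$. We obtain points of the cone $\bG(\CC^n)$ whose non-zero coordinates are indexed by $I^+$ and by $I^-$. A non-zero point of this cone has at most $n-1$ zero coordinates. Hence $q\ge2(q-n+1)$, which contradicts $q\ge2n-1$.

\end{document}
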